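\documentclass{amsbook}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Aa}{\mathfrak{A}}
\newcommand{\Ee}{\mathfrak{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tE}{\widetilde{E}}

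\begin{document}

\frontmatter

\title{Classifying Dilations of Completely Positive Semigroups: From Entanglement to Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L57; Secondary 03E15, 46L55}
\keywords{E$_0$-semigroup, dilation, product system, cocycle conjugacy, Borel reducibility}

\begin{abstract}
Every continuous semigroup of normal unital completely positive maps on $B(H)$ dilates to an E$_0$-semigroup, and the dilation can be taken unital. With existence settled, one wants to know what the dilations are. The standard form of this question, which goes back to Powers and Arveson, asks for a classification of E$_0$-semigroups up to cocycle conjugacy. Arveson answered it for type I. For types II and III there are large families of examples and several partial invariants, but no classification.

We prove that no classification by Borel means exists. Cocycle conjugacy is a complete analytic set, and so is not Borel. It is at least as complicated as isomorphism of countable structures of any kind, and it cannot itself be classified by countable structures. The relation ``$\beta$ dilates $\alpha$'' is as complicated as an analytic preorder can be. All of this remains true within each of the types II$_0$, II$_1$, \dots, II$_\infty$ and III. The statements about cocycle conjugacy also remain true among the unital dilations of any single completely positive semigroup on $B(H)$. The central result is Theorem \ref{thmmain}.

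The proof attaches highly entangled infinite tensor products to the points of a Poisson process, and then recovers them from the growth of Schmidt ranks across fine partitions of time. This invariant makes no reference to units, which is why one argument covers all the types.
\end{abstract}

\maketitle

\tableofcontents

\chapter*{Preface: Background and Terminology}

Hilbert spaces are complex and separable, inner products are linear in the second variable, and $\N = \{1,2,\dots\}$.

A \textbf{Borel field} of Hilbert spaces over a standard Borel space is a family of Hilbert spaces together with a sequence of sections that is total in every fiber and has Borel inner products. A field of operators is Borel if its matrix coefficients with respect to these sections are Borel. We use the following standard facts without further comment (see \cite{Dixmier}, Part II).
\begin{itemize}
\item Tensor products, countable direct sums, and inductive limits along Borel fields of isometries produce Borel fields. By Fubini's theorem, so does direct integration over some of the base variables against Lebesgue measure. Borel fields of operators and measure-preserving Borel changes of variable induce Borel fields of operators on these integrals.
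\item A Borel field with infinite-dimensional fibers is Borel isomorphic to the constant field $\ell^2$, by the Gram--Schmidt process.
\item An operator between two direct integrals over the same measure space is decomposable if it intertwines the scalar multiplication operators.
\end{itemize}

A vector $\eta \in H_1 \otimes H_2$ can be regarded as a Hilbert--Schmidt operator from the conjugate of $H_2$ to $H_1$. The rank of this operator is the \textbf{Schmidt rank} of $\eta$, and we write $\|\eta\|_\op$ for its operator norm. Three elementary properties will be needed.
\begin{itemize}
\item[(S1)] If $\zeta$ has Schmidt rank at most $N$, then $|\la \zeta, \eta \ra| \leq N^{1/2} \|\zeta\| \, \|\eta\|_\op$.
\item[(S2)] If $\eta' \in H_1' \otimes H_2'$ and $\eta'' \in H_1'' \otimes H_2''$, and $\eta' \otimes \eta''$ is viewed in $(H_1' \otimes H_1'') \otimes (H_2' \otimes H_2'')$, then $\|\eta' \otimes \eta''\|_\op \leq \|\eta'\|_\op \|\eta''\|$.
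\item[(S3)] If $H_1 = \int^\oplus H_1(s) \, ds$, then $\|\eta\|_\op^2 \leq \int \|\eta(s)\|_\op^2 \, ds$.
\end{itemize}

The \textbf{angle} between unit vectors is $\angle(\xi,\eta) = \arccos |\la \xi, \eta \ra|$. It satisfies the triangle inequality, being the Fubini--Study metric on rays, and it is preserved by linear isometries. For two sequences of unit vectors, with $\xi_n$ and $\eta_n$ in the same space, we write
\[
\xi \approx \eta \qquad \text{if} \qquad \sum_n \angle(\xi_n, \eta_n)^2 < \infty .
\]
This is an equivalence relation. It holds iff some tail of the product $\prod_n |\la \xi_n, \eta_n \ra|$ is positive.

\mainmatter

\chapter{Introduction to the Classification Problem}

\section{E$_0$-Semigroups and Product Systems}

\begin{definition}
A \textbf{CP$_0$-semigroup} on $B(H)$ is a semigroup $\{\phi_t\}_{t \geq 0}$ of normal unital completely positive maps, with $\phi_0 = \id$, whose orbits are ultraweakly continuous. It is an \textbf{E$_0$-semigroup} if each $\phi_t$ is a *-endomorphism.

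Two E$_0$-semigroups $\alpha$ and $\beta$ are \textbf{conjugate} if $\beta_t = \Ad W \circ \alpha_t \circ \Ad W^*$ for some unitary $W$ and all $t$. They are \textbf{cocycle conjugate} if $\beta$ is conjugate to $\{\Ad U_t \circ \alpha_t\}$ for some strongly continuous family of unitaries with $U_{s+t} = U_s \alpha_s(U_t)$.
\end{definition}

It is convenient to keep a product system and the space on which it acts in a single object.

\begin{definition} \
\begin{enumerate}
\item A \textbf{system} is a Borel field $E = (E_t)_{0 < t \leq \infty}$ of nonzero Hilbert spaces with an associative multiplication, given by a Borel family of unitaries
\[
E_s \otimes E_t \to E_{s+t}, \qquad x \otimes y \mapsto xy \qquad (s < \infty).
\]
A fiber of length zero is understood to be $\com$. The system is \textbf{proper} if every $E_t$ with $t>0$ is infinite-dimensional.
\item An \textbf{embedding} $\theta: E \to E'$ is a family of isometries $\theta_t: E_t \to E_t'$, $0 < t < \infty$, with $\theta_{s+t}(xy) = \theta_s(x) \theta_t(y)$. It is an \textbf{isomorphism} if each $\theta_t$ is unitary. It is \textbf{full} if it is Borel in $t$ and is also defined, and multiplicative, at $t = \infty$.
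\item A \textbf{unit} is a nowhere zero Borel section $(w_t)_{0<t<\infty}$ with $w_{s+t} = w_s w_t$.
\end{enumerate}
\end{definition}

A product of subspaces will always mean the closed span of the products of their elements. We record the basic facts from \cite{ArvesonFock} and \cite{ArvesonBook}, Chapters 2 and 3.
\begin{itemize}
\item For any system $E$, the formula
\[
\alpha^E_t(T)(xy) = x \, (Ty), \qquad x \in E_t, \ y \in E_\infty,
\]
defines an E$_0$-semigroup on $B(E_\infty)$. Continuity in $t$ follows from measurability.
\item Every E$_0$-semigroup $\alpha$ on $B(H)$ has this form, with $E_\infty = H$ and $E_t = \{S \mid \alpha_t(T) S = ST \text{ for all } T\}$. The system is proper unless $\alpha$ consists of automorphisms.
\item Cocycle conjugate semigroups have isomorphic systems.
\item A semigroup has \textbf{type III} if its system has no units, \textbf{type I} if products of units span each $E_t$ with $t<\infty$, and \textbf{type II} otherwise. In types I and II there is an \textbf{index} $n \in \{0,1,\dots,\infty\}$, written as a subscript. It depends only on the units and their inner products.
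\end{itemize}

\section{Dilation}

\begin{definition}
An E$_0$-semigroup $\beta$ on $B(H')$ \textbf{dilates} a CP$_0$-semigroup $\phi$ on $B(H)$ if there is an isometry $V: H \to H'$ with
\begin{equation} \label{eqndilates}
V^* \beta_t(T) V = \phi_t(V^* T V) \qquad \text{for all } t \geq 0, \ T \in B(H').
\end{equation}
Following \cite{Gaebler}, a \textbf{unital strong dilation} of $\phi$ is a tuple $(\Aa, i, \E, \sigma)$ in which $\sigma$ is an E$_0$-semigroup on a W$^*$-algebra $\Aa$, the map $i: B(H) \to \Aa$ is a normal unital embedding, and $\E: \Aa \to B(H)$ is a normal completely positive map with $\E \circ i = \id$ and $\E \circ \sigma_t = \phi_t \circ \E$.
\end{definition}

By Bhat's theorem (\cite{Bhat}; see also \cite{ArvesonBook}, Chapter 8), every CP$_0$-semigroup on $B(H)$ is dilated by an E$_0$-semigroup. When $\phi$ is itself an E$_0$-semigroup, (\ref{eqndilates}) has a familiar meaning in terms of systems.

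\begin{lemma} \label{lemdilationembedding}
If $\alpha^{E'}$ dilates $\alpha^E$, then $E$ embeds in $E'$. Conversely, if $\theta: E \to E'$ is a full embedding, then $\alpha^{E'}$ dilates $\alpha^E$ by means of $V = \theta_\infty$. If moreover $\theta_\infty$ is unitary, the two semigroups are conjugate.
\end{lemma}

\begin{proof}
Assume (\ref{eqndilates}). A comparison of inner products shows that
\[
x \otimes TVy \longmapsto \alpha_t^{E'}(T) V (xy), \qquad x \in E_t, \ y \in E_\infty, \ T \in B(E'_\infty),
\]
extends to an isometry from $E_t \otimes E'_\infty$ into $E'_\infty = E'_t \otimes E'_\infty$. It intertwines the operators $\one \otimes T$, so it equals $\theta_t \otimes \one$ for an isometry $\theta_t$. Thus $V(xy) = \theta_t(x) Vy$, and this identity makes $\theta$ multiplicative.

For the converse, $V = \theta_t \otimes V$ with respect to the factorizations at time $t$. Hence $V^*(\one \otimes T)V = \one \otimes V^*TV$, which is (\ref{eqndilates}).
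\end{proof}

\section{Borel Reducibility}

The normal unital endomorphisms of $B(\ell^2)$ form a Polish space under pointwise norm convergence of their preadjoints, and composition is continuous. The E$_0$-semigroups on $B(\ell^2)$ are a closed set of continuous paths in this space, so they form a Polish space $\Ee$. Its Borel structure is generated by the functions $\alpha \mapsto \la \xi, \alpha_t(T) \eta \ra$.

Conjugacy, cocycle conjugacy and dilation are analytic subsets of $\Ee \times \Ee$. Indeed, each comes from a Borel condition by an existential quantifier over a Polish space of unitaries, unitary paths, or isometries.

\begin{definition}
A relation $R$ on a standard Borel space $X$ \textbf{reduces} to a relation $S$ on $Y$ if there is a Borel map $f: X \to Y$ such that $x \mathrel{R} x'$ iff $f(x) \mathrel{S} f(x')$. An equivalence relation is \textbf{classifiable by countable structures} if it reduces to isomorphism of structures on $\N$ in some countable language. An analytic set is \textbf{complete} if every analytic subset of a standard Borel space is its preimage under a Borel map. A complete analytic set is not Borel.
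\end{definition}

A \textbf{graph} will be a simple graph with vertex set $\N$, and a \textbf{tree} is a connected acyclic graph. We quote three theorems.
\begin{itemize}
\item[(D1)] Isomorphism of structures on $\N$, in any countable language, reduces to isomorphism of graphs. The latter is a complete analytic set (\c{}\cite{FriedmanStanley}).
\item[(D2)] The \textbf{summable relation} on $\{0,1\}^\N$, which holds between $x$ and $y$ iff $\sum_n |x_n - y_n|/n < \infty$, is not classifiable by countable structures (\cite{Hjorth}, Chapter 3).
\item[(D3)] Every analytic preorder reduces to the relation ``$\Gamma$ is isomorphic to a subgraph of $\Delta$'' on trees (\cite{LouveauRosendal}, Section 3). For trees it makes no difference whether the subgraph is required to be induced.
\end{itemize}

\section{Survey of Known Results}

Powers began the study of E$_0$-semigroups up to cocycle conjugacy in \cite{PowersIndex}. Arveson \cite{ArvesonFock} translated the problem into the isomorphism problem for product systems, and showed that the index is a complete invariant in type I. Bhat's theorem then attached a product system to every CP$_0$-semigroup on $B(H)$ through its minimal dilation; \cite{ShalitSkeide} is a recent account of the link between dilations and product systems. Unital dilations were constructed by Sauvageot \cite{Sauvageot}, and continuous ones on arbitrary separable W$^*$-algebras by Gaebler \cite{Gaebler}.

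Beyond type I, progress has come from examples. Powers found the first semigroups of type III \cite{PowersIII} and of type II \cite{PowersII}. Tsirelson \cite{Tsirelson} constructed a continuum of classes of type II$_0$ from random sets, and a continuum of type III from Gaussian processes. Liebscher \cite{Liebscher} associated a measure class of random closed sets to every system with a unit. Further families were distinguished in \cite{BhatSrinivasan}, \cite{IzumiSrinivasan} and \cite{Jankowski}.

This abundance has long suggested that a classification is out of reach. But the number of classes does not measure the difficulty of classifying them. Self-adjoint operators, for instance, have a continuum of unitary equivalence classes, and the spectral theorem classifies them by invariants that are compared through a Borel relation. Precise obstructions to classification are known for von Neumann factors \cite{SasykTornquist} and for ergodic transformations \cite{FRW}. We know of no earlier proof that cocycle conjugacy of E$_0$-semigroups is not Borel.

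Theorem \ref{thmmain} supplies this. Starting from an arbitrary E$_0$-semigroup that does not consist of automorphisms, it produces dilations $\alpha^\Gamma$ with no new units, indexed by graphs, whose cocycle conjugacy class remembers $\Gamma$ exactly. The consequences announced in the abstract are Corollaries \ref{corcomplexity} and \ref{corunital}.

Several ingredients are borrowed. Direct integrals over finite sets of times come from Guichardet's model of Fock space \cite{Guichardet}. Their use over random sets to build product systems is due to Tsirelson and Liebscher, and recovering a random set from the projections onto a subsystem is Liebscher's idea. Placing singular data at one end of an interval is in the spirit of Powers' CP-flows \cite{PowersFlows}. The criterion $\approx$ for comparing infinite tensor products is von Neumann's \cite{vonNeumann}. The new steps are the recognition of a subsystem by Schmidt ranks in Chapter \ref{chapentanglement} and the two-stage coding of Chapter \ref{chapiterated}.

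\chapter{Marked Extensions} \label{chapextensions}

\section{Introduction}
We shall enlarge a system $E$ by allowing finitely many exceptional times, called marks. Away from the marks the new system looks like $E$. Immediately to the right of a mark it looks like a different representation of the local algebras of $E$, and the choice of that representation is where information will be stored.

\section{Modules}

\begin{definition}
A \textbf{module} over a system $E$ is a Borel field $(D_t)_{0 < t \leq \infty}$ of nonzero Hilbert spaces with a Borel family of unitaries $D_s \otimes E_t \to D_{s+t}$, $d \otimes x \mapsto dx$ (for $s < \infty$), such that $(dx)y = d(xy)$.
\end{definition}

Countable direct sums of modules are modules. In particular $D \otimes K$ is a module for any nonzero Hilbert space $K$.

\begin{example}[Infinite Tensor Products]
A \textbf{reference sequence} for $E$ is a sequence $\chi$ of unit vectors $\chi_n \in E_{2^{-n}}$, $n \geq 1$. We think of $\chi_n$ as occupying the interval $(2^{-n}, 2^{-n+1})$. Let $D(\chi)_t$ be the inductive limit of the spaces $E_{t - 2^{-n}}$, for $2^{-n} < t$, under the isometries
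\[
E_{t - 2^{-n}} \to E_{t - 2^{-n-1}}, \qquad x \mapsto \chi_{n+1} x .
\]
Right multiplication makes $D(\chi)$ a module.

Let $\Omega_n \in D(\chi)_{2^{-n}}$ be the image of $\chi_{n+1}$; informally, $\Omega_n = \cdots \chi_{n+2} \chi_{n+1}$. Then
\begin{equation} \label{eqnOmega}
\Omega_k = \Omega_n \chi_n \chi_{n-1} \cdots \chi_{k+1} \qquad (n > k),
\end{equation}
and the subspaces $\Omega_k E_{t - 2^{-k}}$ increase with $k$ and have dense union in $D(\chi)_t$.
\end{example}

\begin{lemma} \label{lemvonneumann}
Let $\gamma: E \to E$ be a full embedding, and let $\chi, \chi'$ be reference sequences with $\gamma \chi \approx \chi'$. Then there is a Borel family of isometries $W_t: D(\chi)_t \to D(\chi')_t$, $0 < t \leq \infty$, with $W(dx) = W(d) \gamma(x)$. They are unitary if all the $\gamma_t$ are.
\end{lemma}

\begin{proof}
Write $\Omega'_n$ for the distinguished vectors of $D(\chi')$. If $\chi' = \gamma \chi$, take $W(\Omega_n x) = \Omega'_n \gamma(x)$. It therefore suffices to treat the case $\gamma = \id$.

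Multiplying the $\chi_n$ by unimodular scalars changes $D(\chi)$ only by an isomorphism of modules, which multiplies each $\Omega_n$ by a scalar. So we may assume $\la \chi_n', \chi_n \ra \geq 0$. Fix $k$ and consider the unit vectors $\Omega_n' \chi_n \cdots \chi_{k+1}$ for $n \geq k$. By (\ref{eqnOmega}), the $n$th and $m$th of them have inner product $\prod_{n < l \leq m} \la \chi_l', \chi_l \ra$. They therefore converge to a unit vector $\widehat\Omega_k$, and
\[
\widehat\Omega_k = \widehat\Omega_{k+1} \chi_{k+1}, \qquad \|\widehat\Omega_k - \Omega_k'\| \to 0 .
\]
The first relation shows that $W(\Omega_k x) = \widehat\Omega_k x$ defines an isometric module map. The second shows that it is onto, since $\Omega'_k x = \Omega_n' (\chi'_n \cdots \chi'_{k+1} x)$ lies within $\|\widehat\Omega_n - \Omega_n'\| \, \|x\|$ of its range for every $n>k$.
\end{proof}

\section{The Extension Defined by a Module}

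\begin{definition}
Let $D$ be a module over $E$. The \textbf{marked extension} $\tE = E \ltimes D$ has fibers $\tE_t = \bigoplus_{k \geq 0} \tE_t^{(k)}$ for $0 < t \leq \infty$, where $\tE_t^{(0)} = E_t$ and
\[
\tE^{(k)}_t = \int^{\oplus}_{0 < s_1 < \dots < s_k < t} E_{s_1} \otimes D_{s_2 - s_1} \otimes \dots \otimes D_{t - s_k} \; ds_1 \cdots ds_k .
\]
A vector of $\tE_t$ is thus a section over the finite subsets of $(0,t)$. We call these subsets \textbf{configurations} and their points \textbf{marks}.

For $\zeta \in \tE_r$ and $\zeta' \in \tE_t$, the value of $\zeta \zeta'$ at $S \cup (r + S')$ is obtained from $\zeta(S) \otimes \zeta'(S')$ by multiplying the last tensor factor of $\zeta(S)$ with the first tensor factor of $\zeta'(S')$.
\end{definition}

\begin{proposition} \label{propextension}
Let $\tE = E \ltimes D$.
\begin{enumerate}
\item $\tE$ is a system, and the inclusion of $E$ is a full embedding.
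\item For $0 \leq a < b \leq t < \infty$, the subspace $\tE_a E_{b-a} \tE_{t-b}$ consists of the sections supported on configurations with no mark in $(a,b)$.
\item The subspaces $\tE_r^{(1)} \tE_{1-r}$, $0 < r < 1$, span a dense subspace of $\tE_1 \ominus E_1$.
\item Let $\gamma: E \to E$ be a full embedding, and let $W_t: D_t \to D'_t$ be a Borel family of isometries into another module, with $W(dx) = W(d)\gamma(x)$. Then $\gamma$ extends to a full embedding $E \ltimes D \to E \ltimes D'$, which consists of unitaries if $\gamma$ and $W$ do.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $(S,S') \mapsto S \cup (r+S')$ is a measure-preserving bijection onto the configurations in $(0,r+t)$ that omit $r$, and the remaining configurations form a null set. The multiplication is unitary on each fiber, so $\tE_r \otimes \tE_t \to \tE_{r+t}$ is unitary. Associativity follows from associativity in $E$ and the module law, and the Borel requirements follow from the facts listed in the Preface. This proves (1) and (2).

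In the same way, $\tE_r^{(1)} \tE_{1-r}$ consists of the sections supported on configurations with exactly one mark in $(0,r)$. As $r$ runs over the rationals these sets cover all nonempty configurations, which gives (3). For (4), apply $\gamma \otimes W \otimes \dots \otimes W$ in each fiber.
\end{proof}

\chapter{Entanglement and Rigidity} \label{chapentanglement}

\section{Introduction}
In general $E \ltimes D$ need not remember which of its vectors carry marks. For example, $E \ltimes E$ is the tensor product of $E$ with a Fock system, and the Weyl automorphisms of that Fock system do not preserve the subsystem $E$. We now show that marks become visible when the reference vectors are entangled more strongly than the vectors of $E$ are at the same scale.

\section{Tame Vectors}

\begin{definition}
Let $(N_m)$ be a sequence of positive integers and $E$ a system. Let $\TT_m(E)$ be the set of $\zeta \in E_1$ whose Schmidt rank in $E_c \otimes E_{1-c}$ is at most $N_m$ for every $c \in 2^{-m}\Z \cap (0,1)$. A vector is \textbf{tame} if it is the limit of a sequence $\zeta_m \in \TT_m(E)$.
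\end{definition}

\begin{lemma} \label{lemalltame}
For every system $E$ there is a sequence $(N_m)$ for which all vectors of $E_1$ are tame.
\end{lemma}

\begin{proof}
Let $\eta_1, \eta_2, \dots$ be dense in $E_1$. Since $E_1 = (E_{2^{-m}})^{\otimes 2^m}$, there is a nonzero finite-dimensional subspace $Q_m \subset E_{2^{-m}}$ such that $Q_m^{\otimes 2^m}$ comes within $1/m$ of each of $\eta_1, \dots, \eta_m$. Put $N_m = (\dim Q_m)^{2^m}$. Then $Q_m^{\otimes 2^m} \subset \TT_m(E)$, and the projections onto these subspaces tend strongly to $\one$.
\end{proof}

For the rest of the chapter, $E$ is a proper system and $(N_m)$ is a fixed sequence as in Lemma \ref{lemalltame}. Tameness in extensions of $E$ always refers to this same sequence. We put
\[
R_n = n \, 2^{n+1} N_{n+1}.
\]

\begin{definition}
A reference sequence $\chi$ is \textbf{entangled} if
\[
\|\chi_n\|_\op \leq R_n^{-1/2} \quad \text{in } E_r \otimes E_{2^{-n} - r}
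\]
for every $n$ and every $r$ in the middle half $[2^{-n-2}, \, 3 \cdot 2^{-n-2}]$ of $[0,2^{-n}]$. An \textbf{entangled module} is a nonempty countable direct sum of modules $D(\chi)$ with $\chi$ entangled.
\end{definition}

\begin{example} \label{exentangled}
For each $n$ choose orthonormal vectors $x_{n,1}, \dots, x_{n,R_n} \in E_{2^{-n-2}}$ and any unit vector $y_n \in E_{2^{-n-1}}$, and let
\[
\chi_n = R_n^{-1/2} \sum_{j=1}^{R_n} x_{n,j} \, y_n \, x_{n,j} .
\]
This is the tensor product of $y_n$ with a vector in the two outer factors whose operator norm is $R_n^{-1/2}$. By (S2), $\chi$ is entangled.
\end{example}

\begin{proposition} \label{proptame}
If $D$ is an entangled module and $\tE = E \ltimes D$, then the tame vectors of $\tE_1$ are exactly the vectors of $E_1$.
\end{proposition}

\begin{proof}
The vectors of $E_1$ are tame by the choice of $(N_m)$. For $\eta \in \tE_1$ put
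\[
\|\eta\|_m = \sup \big\{ |\la \zeta, \eta \ra| \ \big| \ \zeta \in \TT_m(\tE), \ \|\zeta\| \leq 1 \big\} .
\]
These are seminorms bounded by the norm. Hence the vectors with $\|\eta\|_m \to 0$ form a closed subspace, which is orthogonal to every tame vector. It suffices to show that this subspace contains a total subset of $\tE_1 \ominus E_1$.

By Proposition \ref{propextension}(3) we may take $\eta = \eta_0 \eta_1$ with $\eta_0 \in \tE_r^{(1)}$ and $\eta_1 \in \tE_{1-r}$. We may further assume that, for some $k$ and some summand $D(\chi)$ of $D$, the section $\eta_0$ is supported on $s < r - 2^{-k}$ and satisfies
\[
\eta_0(s) \in E_s \otimes \Omega_k E_{r - s - 2^{-k}} .
\]

Let $n > k$ and $m = n+1$. By (\ref{eqnOmega}), $\eta_0(s)$ has $\chi_n$ as a tensor factor, occupying the interval $s + (2^{-n}, 2^{-n+1}) \subset (0,r)$. The middle half of that interval is closed and has length $2^{-m}$, so it contains a point of $2^{-m}\Z$. Let $c(s)$ be the least such point. Splitting $\eta_0$ according to the value of $c(s)$ writes $\eta$ as an orthogonal sum $\sum_c \eta^c$ of at most $2^m$ terms.

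Fix $c$. Then $\eta^c$ lies in $\tE_c^{(1)} \otimes \tE_{1-c}$, and the first factor is a direct integral over the position $s$ of the mark. For each $s$, the cut at $c$ passes through the middle half of the factor $\chi_n$. So (S2) gives $\|\eta^c(s)\|_\op \leq R_n^{-1/2} \|\eta^c(s)\|$, and (S3) gives $\|\eta^c\|_\op \leq R_n^{-1/2} \|\eta^c\|$. By (S1) and the Cauchy--Schwarz inequality,
\[
\|\eta\|_m \leq \sum_c \Big(\frac{N_m}{R_n}\Big)^{1/2} \|\eta^c\| \leq \Big(\frac{2^m N_m}{R_n}\Big)^{1/2} \|\eta\| = \frac{\|\eta\|}{\sqrt{n}} ,
\]
which tends to zero.
\end{proof}

\begin{corollary} \label{corunits}
If $D$ is entangled, every unit of $E \ltimes D$ is a unit of $E$.
\end{corollary}

\begin{proof}
If $w$ is a unit, then $w_1$ has Schmidt rank one across every cut. It is therefore tame and lies in $E_1$. For $t < 1$, the relation $w_t \otimes w_{1-t} \in E_t \otimes E_{1-t}$ forces $w_t \in E_t$. Larger $t$ follow by taking products.
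\end{proof}

\section{Embeddings Between Extensions}

We now fix two entangled modules
\[
D = \bigoplus_{i \in I} D(\chi^i), \qquad D' = \bigoplus_{j \in J} D(\psi^j),
\]
and an embedding $\theta$ of $\tE = E \ltimes D$ into $\tE' = E \ltimes D'$.

\begin{lemma} \label{lemmarks}
For every $t<\infty$, $\theta_t$ maps $E_t$ into $E_t$, and it intertwines the operators of multiplication by any bounded Borel function of the configuration.
\end{lemma}

\begin{proof}
We have $\theta_1 = \theta_c \otimes \theta_{1-c}$ for every $c$, so neither $\theta_1$ nor $\theta_1^*$ increases Schmidt ranks. Both therefore preserve tameness, and by Proposition \ref{proptame} both map $E_1$ into $E_1$.

For $t < 1$ we obtain
\[
\theta_t E_t \otimes \theta_{1-t} E_{1-t} \subset E_t \otimes E_{1-t},
\]
whence $\theta_t E_t \subset E_t$. The same argument applies to $\theta^*$, since $\theta_{1-t}^* E_{1-t} \supset \theta_{1-t}^* \theta_{1-t} E_{1-t} \neq 0$. Taking products extends both inclusions to all $t$. Hence $\theta_t$ intertwines the projections onto $E_t$.

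By multiplicativity and Proposition \ref{propextension}(2), $\theta_t$ intertwines the projections belonging to the events ``no mark in $(a,b)$.'' Countably many of these events separate configurations, so they generate the Borel $\sigma$-algebra, and the lemma follows.
\end{proof}

\begin{theorem}[Rigidity] \label{thmrigidity}
For every $i \in I$ there is $j \in J$ with $\theta \chi^i \approx \psi^j$.
\end{theorem}

\begin{proof}
By Lemma \ref{lemmarks}, each $\theta_t$ preserves the number of marks and is decomposable on the one-mark space. Write
\[
\theta_t(s): E_s \otimes D_{t-s} \to E_s \otimes D'_{t-s}
\]
for its fibers, which are isometries for almost every $s$. The one-mark sections in $\tE_1$ supported on $s < a$ form the subspace $\tE_a^{(1)} \otimes E_{1-a}$, where $\theta_1 = \theta_a \otimes \theta_{1-a}$. We can therefore fix one $s \in (0,1)$ such that, for every rational $a \in (s,1)$, the map $\theta_a(s)$ is an isometry and
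\begin{equation} \label{eqnfiber}
\theta_1(s) = \theta_a(s) \otimes \theta_{1-a} .
\end{equation}
For real $b \in (s,1)$, choose a rational $a \in (s,b)$ and write $\theta_{1-a} = \theta_{b-a} \otimes \theta_{1-b}$. This shows that $\theta_1(s)$ is the tensor product of an isometry with $\theta_{1-b}$ as well.

Let $\Omega_k$ denote the distinguished vectors of $D(\chi^i)$. Choose $k$ with $2^{-k}<1-s$, and unit vectors $x \in E_s$ and $z \in E_{1-s-2^{-k}}$. Put $\eta = x \otimes \Omega_k z$. Since $\theta_1(s) \eta \neq 0$, it is not orthogonal to some vector of the form $\eta' = x' \otimes \Omega'_{k'} z'$, where $\Omega'_{k'}$ belongs to a summand $D(\psi^j)$ and $x', z'$ are unit vectors. By (\ref{eqnOmega}) we may increase $k$ and $k'$, changing $z$ and $z'$ accordingly, so that $k = k'$. For every $n > k$ we then have
\[
\eta = (x \otimes \Omega_n) \, \chi^i_n \cdots \chi^i_{k+1} \, z, \qquad
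\eta' = (x' \otimes \Omega'_n) \, \psi^j_n \cdots \psi^j_{k+1} \, z' .
\]
Apply the previous paragraph with $b = s + 2^{-n}$ and use the multiplicativity of $\theta$. The inner product splits into factors of modulus at most one, and
\[
0 < |\la \eta', \theta_1(s) \eta \ra| \leq \prod_{l=k+1}^n |\la \psi_l^j, \theta \chi_l^i \ra| .
\]
Letting $n \to \infty$ gives $\theta \chi^i \approx \psi^j$.
\end{proof}

\chapter{Coding through Iterated Extensions} \label{chapiterated}

\section{Introduction}
Theorem \ref{thmrigidity} shows that the angles between the reference sequences of an entangled module are asymptotically preserved by every embedding. To code a structure faithfully we also need the converse: each symmetry of the structure must be realized by a map of systems. An arbitrary system may have too few symmetries for this. We therefore extend twice, first to create symmetry and then to break it in a prescribed way.

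Throughout the chapter, $F$ is a proper system and $K = \ell^2(\N)$, with standard basis $(e_i)$.

\section{The First Extension}
Choose an entangled reference sequence $\kappa$ for $F$, and let
\[
G = F \ltimes \big( D(\kappa) \otimes K \big).
\]
The module here is a countable direct sum of copies of $D(\kappa)$, so it is entangled. The one-mark space of $G$ is
\[
G_t^{(1)} = Y_t \otimes K, \qquad \text{where } Y_t = \big(F \ltimes D(\kappa)\big)_t^{(1)} .
\]
By Proposition \ref{propextension}(4), every isometry $u$ of $K$ induces a full embedding $\gamma_u: G \to G$. It is the identity on $F$, acts as $\one \otimes u$ on one-mark spaces, and consists of unitaries if $u$ is unitary.

\section{The Second Extension}
We now apply Chapter \ref{chapentanglement} to the proper system $G$, and let $(R_n)$ be the resulting sequence. Fix orthonormal vectors $x_{n,1}, \dots, x_{n,R_n} \in F_{2^{-n-2}}$ and unit vectors $y_n \in Y_{2^{-n-1}}$. For a sequence $\xi = (\xi_n)$ of unit vectors in $K$, put
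\[
\chi[\xi]_n = R_n^{-1/2} \sum_{j=1}^{R_n} x_{n,j} \, (y_n \otimes \xi_n) \, x_{n,j} \in G_{2^{-n}} .
\]
By Example \ref{exentangled}, $\chi[\xi]$ is an entangled reference sequence for $G$. Moreover,
\begin{equation} \label{eqnchi}
\la \chi[\xi]_n, \chi[\eta]_n \ra = \la \xi_n, \eta_n \ra, \qquad \gamma_u \chi[\xi] = \chi[u\xi] .
\end{equation}

\begin{definition}
A \textbf{pattern} is a nonempty countable set $\XX$ of sequences of unit vectors in $K$, no two of which are related by $\approx$. Its system is
\[
E^\XX = G \ltimes \bigoplus_{\xi \in \XX} D(\chi[\xi]) .
\]
\end{definition}

\begin{proposition} \label{proppatterns}
Let $\XX$ and $\YY$ be patterns.
\begin{enumerate}
\item $F$ is a fully embedded subsystem of $E^\XX$ with $F_t \neq E^\XX_t$ for all $t>0$, and the two systems have the same units.
\item Suppose that $u$ is an isometry of $K$ and $f: \XX \to \YY$ is an injection with $u\xi \approx f(\xi)$ for all $\xi \in \XX$. Then there is a full embedding $E^\XX \to E^\YY$ that is the identity on $F$. It consists of unitaries if $u$ and $f$ are onto.
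\item If $E^\XX$ embeds in $E^\YY$, there is a map $f: \XX \to \YY$ such that
\begin{equation} \label{eqnangles}
\sum_n \Big| \angle(\xi_n, \xi'_n) - \angle\big(f(\xi)_n, f(\xi')_n\big) \Big|^2 < \infty \qquad \text{for all } \xi, \xi' \in \XX .
\end{equation}
If the systems are isomorphic, $f$ can be taken bijective.
\end{enumerate}
\end{proposition}

\begin{proof} \
\begin{enumerate}
\item Apply Proposition \ref{propextension}(1) and Corollary \ref{corunits} to each of the two extensions.

\item By (\ref{eqnchi}), $\gamma_u \chi[\xi] \approx \chi[f(\xi)]$. Lemma \ref{lemvonneumann} provides isometries from $D(\chi[\xi])$ to $D(\chi[f(\xi)])$ compatible with $\gamma_u$. Their direct sum is isometric because $f$ is injective. Now apply Proposition \ref{propextension}(4).

\item Let $\theta$ be an embedding. Theorem \ref{thmrigidity} gives a map $f$ with $\theta \chi[\xi] \approx \chi[f(\xi)]$. Since $\theta$ preserves angles, (\ref{eqnchi}) and the triangle inequality bound the quantity inside the absolute value in (\ref{eqnangles}) by
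\[
\angle\big(\theta\chi[\xi]_n, \chi[f(\xi)]_n\big) + \angle\big(\theta\chi[\xi']_n, \chi[f(\xi')]_n\big),
\]
which is square summable.

If $\theta$ is an isomorphism, its inverse yields a map $g: \YY \to \XX$ in the same way, and
\[
\chi[\xi] \approx \theta^{-1} \chi[f(\xi)] \approx \chi[g(f(\xi))] .
\]
Hence $\xi \approx g(f(\xi))$, so $g \circ f = \id$ by the definition of a pattern. Symmetrically, $f \circ g = \id$. \qedhere
\end{enumerate}
\end{proof}

\chapter{The Complexity of Classification} \label{chapcomplexity}

\section{The Central Theorem}

\begin{theorem} \label{thmmain}
Let $\alpha$ be an E$_0$-semigroup on $B(H)$ that does not consist of automorphisms. There are Borel maps $\Gamma \mapsto \alpha^\Gamma$ and $x \mapsto \alpha^x$, from the space of graphs and from $\{0,1\}^\N$ into $\Ee$, with the following properties.
\begin{enumerate}
\item Every $\alpha^\Gamma$ and every $\alpha^x$ dilates $\alpha$. It has type II$_n$ if $\alpha$ has type I$_n$ or II$_n$, and type III if $\alpha$ has type III.
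\item For graphs $\Gamma$ and $\Delta$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ and $\Delta$ are isomorphic;
\item $\alpha^\Gamma$ and $\alpha^\Delta$ are conjugate;
\item $\alpha^\Gamma$ and $\alpha^\Delta$ are cocycle conjugate.
\end{enumerate}
\item For graphs without isolated vertices, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is isomorphic to a subgraph of $\Delta$;
\item $\alpha^\Delta$ dilates $\alpha^\Gamma$;
\item the system of $\alpha^\Gamma$ embeds in that of $\alpha^\Delta$.
\end{enumerate}
\item The semigroups $\alpha^x$ and $\alpha^y$ are conjugate iff they are cocycle conjugate iff $\sum_n |x_n - y_n|/n < \infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F$ be the system of $\alpha$. It is proper, so Chapter \ref{chapiterated} applies.

For a graph $\Gamma$, let $\XX_\Gamma$ consist of the constant sequences with values
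\[
e_i \quad (i \in \N) \qquad \text{and} \qquad \frac{e_i + e_j}{\sqrt{2}} \quad (\{i,j\} \text{ an edge of } \Gamma).
\]
We call these members the vertices and the edges of $\XX_\Gamma$. For $x \in \{0,1\}^\N$, put $a_n(x) = \frac12 (1 + x_n/\sqrt{n})$, and let $\XX_x$ consist of the constant sequence $e_1$ and the sequence
\[
\cos(a_n(x)) \, e_1 + \sin(a_n(x)) \, e_2 .
\]
All these sets are patterns. Let $\alpha^\Gamma$ and $\alpha^x$ be the E$_0$-semigroups of the corresponding systems.

The system $G$ does not depend on the parameter $\Gamma$ or $x$. The second module is a direct sum indexed by a subset of a fixed countable set, and both the subset and the reference vectors are Borel functions of the parameter. Carrying the parameter along as an additional base variable, we find that the spaces $E^\XX_t$ and their multiplication are jointly Borel. A Borel trivialization of the infinite-dimensional field $E^\XX_\infty$ then turns our two families into Borel maps into $\Ee$.

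\smallskip
(1) The dilation statement follows from Proposition \ref{proppatterns}(1) and Lemma \ref{lemdilationembedding}. The systems $E^\XX$ and $F$ have the same units, and hence the same index when there are any. Products of units lie in $F_t \neq E^\XX_t$, so $E^\XX$ is not of type I.

\smallskip
(2) and (3). An injection $\pi: \N \to \N$ that carries edges of $\Gamma$ to edges of $\Delta$ defines an isometry $e_i \mapsto e_{\pi(i)}$ of $K$ carrying $\XX_\Gamma$ into $\XX_\Delta$. If $\pi$ is a graph isomorphism, this isometry is unitary and carries $\XX_\Gamma$ onto $\XX_\Delta$. By Proposition \ref{proppatterns}(2) and Lemma \ref{lemdilationembedding}, (a) implies (b) in both parts. That (b) implies (c) is trivial in (2), and is Lemma \ref{lemdilationembedding} in (3).

Assume (c). Proposition \ref{proppatterns}(3) gives a map $f: \XX_\Gamma \to \XX_\Delta$, which is bijective in case (2). Since the sequences are constant, (\ref{eqnangles}) says that $f$ preserves angles exactly. In particular $f$ is injective. The angle between two distinct members of a graph pattern is
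\begin{itemize}
\item $\pi/4$ for an edge and one of its endpoints,
\item $\pi/3$ for two edges with a common endpoint, and
\item $\pi/2$ in all other cases.
\end{itemize}
Consequently a member is an edge iff it makes the angle $\pi/4$ with two members that are orthogonal to each other. So $f$ maps edges to edges, and it maps the endpoints of an edge to the endpoints of its image.

In case (3) every vertex is an endpoint of some edge, so $f$ restricts to an injection of the vertices that preserves adjacency. In case (2) the same reasoning applies to $f^{-1}$, so $f$ maps vertices onto vertices and restricts to a graph isomorphism. This proves (a) in both parts.

\smallskip
(4) Note that $|a_n(x) - a_n(y)|^2 = |x_n - y_n|/4n$. If this is summable, Proposition \ref{proppatterns}(2) with $u = \one$ shows that $\alpha^x$ and $\alpha^y$ are conjugate. Conversely, if they are cocycle conjugate, there is a bijection $f: \XX_x \to \XX_y$ satisfying (\ref{eqnangles}). The angle between the $n$th terms of the two members of $\XX_x$ is $a_n(x)$, and likewise for $y$. Hence $\sum_n |a_n(x) - a_n(y)|^2 < \infty$.
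\end{proof}

\section{Consequences for E$_0$-Semigroups}

\begin{corollary} \label{corcomplexity}
Fix one of the types II$_n$, $0 \leq n \leq \infty$, or III. Each of the following reductions can be made with values in the E$_0$-semigroups of that type.
\begin{enumerate}
\item Isomorphism of countable structures reduces to cocycle conjugacy. Hence cocycle conjugacy is a complete analytic set, and no Borel subset of $\Ee \times \Ee$ agrees with it on the semigroups of the given type.
\item The summable relation reduces to cocycle conjugacy. Hence the semigroups of the given type are not classifiable by countable structures.
\item Every analytic preorder reduces to the relation ``$\beta$ dilates $\alpha$,'' and the same map reduces it to embeddability of product systems. Hence every analytic equivalence relation reduces to the relation ``each dilates the other.''
\end{enumerate}
Statements (1) and (2) also hold for conjugacy.
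\end{corollary}

\begin{proof}
Apply Theorem \ref{thmmain} with $\alpha$ a CCR flow of index $n$ when $n \geq 1$, a semigroup of type II$_0$ (\cite{Tsirelson}) when $n = 0$, and a semigroup of type III (\cite{PowersIII}) in the remaining case. Then combine parts (2), (4) and (3) of the theorem with (D1), (D2) and (D3) respectively.
\end{proof}

Thus an invariant of cocycle conjugacy is incomplete, in every type other than I, whenever it is computed in a Borel way and its values are compared by a Borel relation. This covers real numbers, measure classes, and operators up to unitary equivalence. It is also incomplete if it is computed in a Borel way and its values are countable groups, rings, or other countable structures up to isomorphism.

\begin{remark}[Other factors]
Let $M$ be a factor. The operators in $B(H) \mathbin{\overline{\otimes}} M$ that intertwine the identity with $\alpha^E_t \otimes \id$ commute with $\one \otimes M$, so they are just the elements of $E_t \otimes \one$. The system $E$ is therefore a cocycle conjugacy invariant of $\alpha^E \otimes \id$. It follows that the equivalences in parts (2) and (4) of Theorem \ref{thmmain} survive tensoring with $M$, and so they can be realized on every infinite factor.
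\end{remark}

\section{Consequences for Unital Dilations}

A CP$_0$-semigroup on $B(H)$ has only one minimal dilation in the sense of Bhat. Its unital dilations behave quite differently. Call two unital strong dilations \textbf{isomorphic} if some *-isomorphism of their algebras intertwines the embeddings, the maps $\E$, and the semigroups.

\begin{corollary} \label{corunital}
Let $\phi$ be any CP$_0$-semigroup on $B(H)$. There is a family of unital strong dilations of $\phi$ on type I factors, indexed by graphs and with semigroups depending on the graph in a Borel way, for which the following are equivalent:
\begin{enumerate}
\item two graphs are isomorphic;
\item the corresponding dilations are isomorphic;
\item their E$_0$-semigroups are cocycle conjugate.
\end{enumerate}
There is a similar family for the summable relation.
\end{corollary}

\begin{proof}
By Bhat's theorem some E$_0$-semigroup $\alpha$ dilates $\phi$, by means of an isometry $V$. If $\alpha$ consists of automorphisms, we tensor it with a CCR flow and tensor $V$ with the vacuum vector. This preserves (\ref{eqndilates}) because the vacuum state is invariant. So we may assume that the system $F$ of $\alpha$ is proper.

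Let $\XX$ be one of the patterns in the proof of Theorem \ref{thmmain}, and regard $V$ as an isometry into $E^\XX_\infty \supset F_\infty$. By Lemma \ref{lemdilationembedding}, the semigroup $\alpha^\XX$ of $E^\XX$ dilates $\phi$ by means of $V$. Fix a unit vector $h_0 \in H$, put $\widetilde{V} h = Vh \otimes h_0$, and define
\begin{gather*}
\Aa = B(E^\XX_\infty \otimes H), \qquad \sigma_t = \alpha^\XX_t \otimes \id, \qquad \E(T) = \widetilde{V}^* T \widetilde{V},\\
i(a) = V a V^* \otimes \one + (\one - VV^*) \otimes a .
\end{gather*}
Then $i$ is a normal unital embedding and $\E \circ i = \id$. The identity $\E \circ \sigma_t = \phi_t \circ \E$ holds on elementary tensors by (\ref{eqndilates}), and hence everywhere. So this is a unital strong dilation.

The system of $\sigma$ is isomorphic to $E^\XX$, so (3) implies (1) as in Theorem \ref{thmmain}. If (1) holds, Proposition \ref{proppatterns}(2) gives a full isomorphism $\theta$ with $\theta_\infty V = V$. The unitary $\theta_\infty \otimes \one$ then intertwines $i$, $\E$ and $\sigma$, which gives (2). Finally, (2) implies (3) because every isomorphism of type I factors is spatial. The same argument applies to the patterns $\XX_x$.
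\end{proof}

\begin{remark}
We do not claim that these unital dilations are generated by the algebras $\sigma_t(i(B(H)))$. We also note that Corollary \ref{corcomplexity}(3) determines the complexity of the dilation relation exactly, whereas for cocycle conjugacy it is the complexity as a subset of $\Ee \times \Ee$ that has been determined. As an equivalence relation, cocycle conjugacy lies strictly above isomorphism of countable structures. Its exact position under Borel reducibility is left open.
\end{remark}

\backmatter

\begin{thebibliography}{FRW11}

\bibitem[Arv89]{ArvesonFock} W. Arveson, \emph{Continuous analogues of Fock space}, Mem. Amer. Math. Soc. \textbf{80} (1989), no. 409.

\bibitem[Arv03]{ArvesonBook} W. Arveson, \emph{Noncommutative dynamics and $E$-semigroups}, Springer, 2003.

\bibitem[Bha96]{Bhat} B. V. R. Bhat, \emph{An index theory for quantum dynamical semigroups}, Trans. Amer. Math. Soc. \textbf{348} (1996), 561--583.

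\bibitem[BS05]{BhatSrinivasan} B. V. R. Bhat and R. Srinivasan, \emph{On product systems arising from sum systems}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{8} (2005), 1--31.

\bibitem[Dix81]{Dixmier} J. Dixmier, \emph{Von Neumann algebras}, North-Holland, 1981.

\bibitem[FRW11]{FRW} M. Foreman, D. J. Rudolph, and B. Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. (2) \textbf{173} (2011), 1529--1586.

\bibitem[FS89]{FriedmanStanley} H. Friedman and L. Stanley, \emph{A Borel reducibility theory for classes of countable structures}, J. Symbolic Logic \textbf{54} (1989), 894--914.

\bibitem[Gae13]{Gaebler} D. J. Gaebler, \emph{Unital dilations of completely positive semigroups: from combinatorics to continuity}, arXiv preprint, September 2013.

\bibitem[Gui72]{Guichardet} A. Guichardet, \emph{Symmetric Hilbert spaces and related topics}, Lecture Notes in Math. 261, Springer, 1972.

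\bibitem[Hjo00]{Hjorth} G. Hjorth, \emph{Classification and orbit equivalence relations}, Math. Surveys Monogr. 75, Amer. Math. Soc., 2000.

\bibitem[IS08]{IzumiSrinivasan} M. Izumi and R. Srinivasan, \emph{Generalized CCR flows}, Comm. Math. Phys. \textbf{281} (2008), 529--571.

\bibitem[Jan10]{Jankowski} C. Jankowski, \emph{On type II$_0$ $E_0$-semigroups induced by boundary weight doubles}, J. Funct. Anal. \textbf{258} (2010), 3413--3451.

\bibitem[Lie09]{Liebscher} V. Liebscher, \emph{Random sets and invariants for (type II) continuous tensor product systems of Hilbert spaces}, Mem. Amer. Math. Soc. \textbf{199} (2009), no. 930.

\bibitem[LR05]{LouveauRosendal} A. Louveau and C. Rosendal, \emph{Complete analytic equivalence relations}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4839--4866.

\bibitem[vN39]{vonNeumann} J. von Neumann, \emph{On infinite direct products}, Compositio Math. \textbf{6} (1939), 1--77.

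\bibitem[Pow87]{PowersIII} R. T. Powers, \emph{A non-spatial continuous semigroup of *-endomorphisms of $B(H)$}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), 1053--1069.

\bibitem[Pow88]{PowersIndex} R. T. Powers, \emph{An index theory for semigroups of *-endomorphisms of $B(H)$ and type II$_1$ factors}, Canad. J. Math. \textbf{40} (1988), 86--114.

\bibitem[Pow99]{PowersII} R. T. Powers, \emph{New examples of continuous spatial semigroups of *-endomorphisms of $B(H)$}, Internat. J. Math. \textbf{10} (1999), 215--288.

\bibitem[Pow03]{PowersFlows} R. T. Powers, \emph{Continuous spatial semigroups of completely positive maps of $B(H)$}, New York J. Math. \textbf{9} (2003), 165--269.

\bibitem[ST09]{SasykTornquist} R. Sasyk and A. T\"ornquist, \emph{The classification problem for von Neumann factors}, J. Funct. Anal. \textbf{256} (2009), 2710--2724.

\bibitem[Sau86]{Sauvageot} J.-L. Sauvageot, \emph{Markov quantum semigroups admit covariant Markov C$^*$-dilations}, Comm. Math. Phys. \textbf{106} (1986), 91--103.

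\bibitem[SS20]{ShalitSkeide} O. M. Shalit and M. Skeide, \emph{CP-semigroups and dilations, subproduct systems and superproduct systems: the multi-parameter case and beyond}, arXiv:2003.05166.

\bibitem[Tsi03]{Tsirelson} B. Tsirelson, \emph{Non-isomorphic product systems}, Advances in quantum dynamics, Contemp. Math. 335, Amer. Math. Soc., 2003, pp. 273--328.

\end{thebibliography}

\end{document}
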